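\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}

\begin{document}

\title{Growth of Hankel determinants of univalent functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Taylor coefficients in the class $\SSS$ of normalized univalent functions satisfy
\begin{equation}\label{abs}
\max_{f\in\SSS}\left|a_na_{n+2}-a_{n+1}^2\right|\asymp n^{6-4\sqrt2}.\tag{\dag}
\end{equation}
The earlier upper estimate, due to Pommerenke (1967), has an exponent just below $\frac12$, and $\frac12$ is sharp for mean univalent functions by a result of Hayman (1968). For the Hankel determinants of order $q\ge3$ the best exponent is shown to be $6-4\sqrt2-(q-2)(1-\gamma)$, where $\gamma$ is the Carleson--Jones constant. The growth of the determinants of an individual function is also described.
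\end{abstract}

\maketitle

\section{Introduction and results}

Write $\D$ for the open unit disc, $\T$ for its boundary and $\U$ for the class of univalent, that is, analytic and injective, functions in $\D$. The members of $\U$ of the form $f(z)=z+a_2z^2+\cdots$ make up the class $\SSS$, which is a compact metrizable space under locally uniform convergence. For $q,n\in\N$, the Hankel determinant of $f\in\SSS$ is
$$
H_q(n,f)=\det\left(a_{n+i+j}\right)_{i,j=0}^{q-1},
$$
so that $H_1(n,f)=a_n$ and $H_2(n,f)=a_na_{n+2}-a_{n+1}^2$. The classical facts on univalent functions that are used below can be found in \cite{Duren} and \cite{PomBook}.

Although $|a_n|$ may be as large as $n$, the determinants of order $q\ge2$ are much smaller than $n^q$. In 1966 Pommerenke \cite{Pom66} proved that $H_q(n,f)=O(n^{2-q})$ for starlike functions, the exponent being best possible, and in 1980 Noor \cite{Noor} extended this to close-to-convex functions. For the whole class, Pommerenke \cite{Pom67} obtained in 1967 the estimate
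\begin{equation}\label{pom}
|H_q(n,f)|\lesssim n^{\frac32-\left(\frac12+\delta\right)q},\quad n\in\N,\quad f\in\SSS,
\end{equation}
where $q\ge2$ and $\delta>\frac1{4000}$ is an absolute constant. In 1968 Hayman \cite{Hayman} showed that $\frac12$ is the exact exponent for $H_2$ in the larger class of areally mean univalent functions, and in 1976 Noonan and Thomas \cite{NT} settled the case $q=2$ for areally mean $p$-valent functions. The best exponents for $\SSS$ itself are asked for in Hayman's collection of problems \cite[Problem~6.14]{HL}. To our knowledge they have not been found for any $q\ge2$, and \eqref{pom} has remained the best estimate for the whole class.

Our answer involves the numbers $\kappa=6-4\sqrt2=0.3431\ldots$ and
$$
\gamma=\sup_{g}\,\limsup_{r\to1^-}\frac{\log\int_\T|g'(r\zeta)|\,|d\zeta|}{\log\frac1{1-r}},
$$
where the supremum is taken over all bounded $g\in\U$. In 1992 Carleson and Jones \cite{CJ} showed that $\gamma-1$ is the best exponent for the coefficients of bounded univalent functions, and that the conformal maps of the exterior disc give the same constant. Its value is unknown, but
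\begin{equation}\label{gamma}
0.23<\gamma\le\tfrac14.
\end{equation}
The lower bound is due to Beliaev and Smirnov \cite{BS}. The upper bound is the case $t=1$ of the inequality $B_b(t)\le t^2/4$, $|t|\le2$, for the bounded universal integral means spectrum. That inequality was proved in 2026 by Binder, Ivrii, Prause and Smirnov \cite{BIPS}, who built on the proof of Brennan's conjecture in \cite{OpenAI}. Our main result reads as follows.

\begin{theorem}\label{T1}
The second Hankel determinant satisfies
\begin{equation}\label{main1}
\max_{f\in\SSS}|H_2(n,f)|\asymp n^{\kappa},\quad n\in\N.
\end{equation}
Moreover, for each $q\ge2$,
\begin{equation}\label{main2}
\limsup_{n\to\infty}\frac{\log\max_{f\in\SSS}|H_q(n,f)|}{\log n}=\lambda_q,\quad\text{where}\quad\lambda_q=\kappa-(q-2)(1-\gamma).
\end{equation}
\end{theorem}

For $q=2$ this gives the exact order of growth, and it lies strictly between the orders for starlike and for mean univalent functions. For $q\ge3$ the theorem does not give a numerical value. It shows that finding the best exponent for any one such $q$ is the same problem as finding $\gamma$. By \eqref{gamma} we have $\lambda_q\le\kappa-\frac34(q-2)$, which improves \eqref{pom} for every $q\ge2$. For instance, $-0.427<\lambda_3<-0.406$, whereas the exponent in \eqref{pom} is $-3\delta$. Of \eqref{gamma}, the proof of the upper estimates uses only $\gamma<\kappa$ and, when $q\ge3$, also $\gamma\ge10-4\sqrt6=0.202\ldots$. The lower estimates do not use \eqref{gamma}.

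Theorem~\ref{T1} is proved in Section~\ref{sec2}. One step draws on an estimate used by P\'erez-Gonz\'alez, R\"atty\"a and Vesikko \cite{PRV}, who characterized the univalent functions in Hardy spaces by integral means of the derivative. They apply H\"older's inequality so as to split off an integral of $\Delta|f|^p$, which univalence controls in terms of the maximum modulus. We use such a bound for $\Delta|f|$ when integrating against the measure $|f'/f|\,|d\zeta|$ in place of arc length, and in the presence of a polynomial weight. The outcome is inequality \eqref{A} below, which bounds a weighted mean of $f'$ by the value of $f$ at a single point, with no logarithmic loss. For related unweighted estimates, see \cite{Baernstein} and \cite{Makarov}.

Three further ideas are borrowed. The reduction of the determinant by polynomials which vanish at successively chosen maximum points goes back to Pommerenke \cite{Pom66,Pom67}. Inequality \eqref{B} is a many-point form of the two-point bound of Lucas \cite{Lucas}. The perturbation used for the lower estimates is modelled on the way in which Carleson and Jones \cite{CJ} pass from lengths to single coefficients.

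The functions that we construct for Theorem~\ref{T1} depend on $n$, so it is natural to ask what one function can do. Recall that a subset of $\SSS$ is residual if it contains a dense $G_\delta$ set.

\begin{theorem}\label{T2}
Each $f\in\SSS$ satisfies $H_2(n,f)=o(n^\kappa)$ as $n\to\infty$. However, if $\e_n>0$ and $\e_n\to0$, then
$$
\limsup_{n\to\infty}\frac{|H_2(n,f)|}{\e_nn^\kappa}=\infty\quad\text{and}\quad
\limsup_{n\to\infty}\frac{\log|H_q(n,f)|}{\log n}=\lambda_q,\quad q\ge2,
$$
for all $f$ in a residual subset of $\SSS$.
\end{theorem}

Thus the exponents cannot be lowered even if the constants are allowed to depend on the function. The proof is given in Section~\ref{sec3}.

We close the introduction with notation. The relations $a\lesssim b$ and $b\gtrsim a$ mean that $a\le Cb$, and $a\asymp b$ means that both $a\lesssim b$ and $b\lesssim a$ hold. The constant $C>0$ may depend on $q$ and on other parameters or auxiliary maps that have been fixed, but never on $n$. The length of an arc $I$ is $|I|$, the area measure is $dA$, and $D(z,r)$ is the open disc with center $z$ and radius $r$.

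\section{Proof of Theorem~\ref{T1}}\label{sec2}

Throughout, $q\ge2$, $n\ge2$ and $r_n=1-\frac1n$. For an arc $J\subset\T$ we write
$$
L_n(f,J)=\int_J|f'(r_n\zeta)|\,|d\zeta|.
$$
Let $\U_0$ consist of the zero-free members of $\U$. By the Schwarz lemma, each $f\in\SSS$ omits a value $w_f$ with $|w_f|\le1$, and so $f-w_f\in\U_0$.

The upper estimates rest on two inequalities, which we state now and prove after they have been used. First, let $\alpha>\gamma$, $0<\tau<2$ and $m\ge0$. If $h\in\U_0$ and $\Pi(z)=\prod_{j=1}^m(1-\ol z_jz)$ with $z_j\in\D$, then
\begin{equation}\label{A}
\int_\T|h'(r_n\zeta)|\,|\Pi(r_n\zeta)|^2\,|d\zeta|\lesssim\max_{|z|\le r_{2n}}|h(z)|\,|\Pi(z)|^\tau\big(n(1-|z|)\big)^\alpha,
\end{equation}
with a constant depending only on $\alpha$, $\tau$ and $m$. Second, let $c_1,\dots,c_m>0$. If $h\in\U_0$, $|h(0)|\le1$, $z_1,\dots,z_m\in\D$ and $x_k=\log^+|h(z_k)|$, then
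\begin{equation}\label{B}
\sum_{i,j=1}^mc_ic_j\min\{x_i,x_j\}\le2\sum_{i,j=1}^mc_ic_j\log\frac1{|1-\ol z_iz_j|}+C,
\end{equation}
where $C$ depends only on $c_1,\dots,c_m$.

Fix $\gamma<\alpha\le\kappa$, which is possible by \eqref{gamma}, and $4(\sqrt2-1)\le\tau<2$. Let $f\in\SSS$ and $h=f-w_f$. Put $\Pi_0=1$. For $k=1,\dots,q$, let $z_k$ be a point at which the maximum in \eqref{A} is attained for $\Pi=\Pi_{k-1}$, and put $\Pi_k(z)=(1-\ol z_kz)\Pi_{k-1}(z)$.

Define a linear functional on polynomials by $\Lambda(w^j)=a_{n+j}$, and let $P_k(w)=\prod_{i=1}^k(w-\ol z_i)$, with $P_0=1$. Since $P_k$ is monic of degree $k$, row and column operations give
$$
H_q(n,f)=\det\big(\Lambda(P_iP_j)\big)_{i,j=0}^{q-1}.
$$
Cauchy's formula for $f'$ and the identity $\frac1{n+j}=\int_0^1t^{n+j-1}\,dt$ yield
$$
\Lambda(P)=\frac1{2\pi}\int_\T f'(z)z^{1-n}\left(\int_0^1P(t/z)\,t^{n-1}\,dt\right)|d\zeta|,\quad z=r_n\zeta.
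$$
For $|z|=r_n$ we have $|z|^{1-n}\le e$ and $|1-\ol z_iz|\ge\frac1n$. Hence $|t-\ol z_iz|\le(1+n(1-t))|1-\ol z_iz|$, and so
$$
|P_k(t/z)|\le2^k(1+n(1-t))^k\,|\Pi_k(z)|.
$$
As $\int_0^1(1+n(1-t))^{2q}t^{n-1}\,dt\lesssim\frac1n$, the Cauchy--Schwarz inequality shows that
$$
|\Lambda(P_iP_j)|\lesssim\frac{\sqrt{N_iN_j}}n,\quad\text{where}\quad N_k=\int_\T|h'(r_n\zeta)|\,|\Pi_k(r_n\zeta)|^2\,|d\zeta|.
$$
Therefore $|H_q(n,f)|\lesssim n^{-q}N_0\cdots N_{q-1}$. With $x_k=\log^+|h(z_k)|$, inequality \eqref{A} now gives
\begin{equation}\label{up1}
|H_q(n,f)|\lesssim n^{-q}e^{x_1+\dots+x_q}\prod_{k=1}^q\big(n(1-|z_k|)\big)^\alpha\prod_{i<j}|1-\ol z_iz_j|^\tau.
\end{equation}

The right-hand side is symmetric in the points, so we may relabel them to have $x_1\ge\dots\ge x_q\ge x_{q+1}=0$. Put
$$
\mu_1=2,\quad\mu_2=\kappa,\quad\mu_k=\alpha\quad(k\ge3),\quad c_k=\sqrt{\mu_k/2}.
$$
Then $c_1=1$ and $c_2=\sqrt2-1$. For $k\ge3$ we have $c_2\ge c_k\ge\sqrt3-\sqrt2\ge\sqrt k-\sqrt{k-1}$, because $\kappa\ge\alpha>\gamma\ge10-4\sqrt6$. Thus $4c_ic_j\le\tau$ for $i\ne j$, and $c_1+\dots+c_k\ge\sqrt k$ for all $k$. The latter implies
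$$
\sum_{i,j=1}^qc_ic_j\min\{x_i,x_j\}=\sum_{k=1}^q(c_1+\dots+c_k)^2(x_k-x_{k+1})\ge\sum_{k=1}^qk(x_k-x_{k+1})=\sum_{k=1}^qx_k.
$$
By combining this with \eqref{B} and \eqref{up1} we obtain
\begin{equation}\label{up2}
|H_q(n,f)|\lesssim n^{\kappa-(q-2)(1-\alpha)}\prod_{k=1}^q\big(n(1-|z_k|)\big)^{\alpha-\mu_k}\prod_{i<j}|1-\ol z_iz_j|^{\tau-4c_ic_j}.
\end{equation}
Every factor in the two products is bounded, since $n(1-|z_k|)\ge\frac12$ and $\alpha\le\mu_k$. For $q=2$ this is the upper estimate in \eqref{main1}. Letting $\alpha\to\gamma$ gives the one in \eqref{main2}.

\medskip

We next prove \eqref{B}. Koebe's one-quarter theorem gives
\begin{equation}\label{bloch}
(1-|z|^2)\left|\frac{h'(z)}{h(z)}\right|\le4,\quad z\in\D,\quad h\in\U_0.
\end{equation}
Replacing $h(z)$ by $h(\rho z)$ and $z_k$ by $z_k/\rho$, and letting $\rho\to1^-$ at the end, we may assume that $h$ is univalent and zero-free in a neighborhood of $\ol\D$. Put
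$$
\Phi(x)=\sum_{k=1}^mc_k\min\{\max\{x,0\},x_k\},\quad u=\Phi(\log|h|),
$$
and denote the left-hand side of \eqref{B} by $E$. Then $u(0)=0$ and
$$
E=\sum_{k=1}^mc_ku(z_k)=\int_{\mathbb R}\Phi'(x)^2\,dx.
$$
Let $U=\operatorname{Re}\sum_jb_jz^j$ be the Poisson integral of $u|_\T$. The Dirichlet principle and the univalence of $h$ show that
$$
\pi\sum_{j\ge1}j|b_j|^2\le\int_\D|\nabla u|^2\,dA\le\int_\C\frac{\Phi'(\log|w|)^2}{|w|^2}\,dA(w)=2\pi E.
$$

Further, $U-u$ is bounded by a constant depending only on $c_1+\dots+c_m$. To see this, let $b\in\D$, $T_b(z)=(z+b)/(1+\ol bz)$ and $H=(h\circ T_b)/h(b)$. By \eqref{bloch} we have $H=1+cF$ with $|c|\le4$ and $F\in\SSS$. The class $\SSS$ is bounded in the Hardy space $H^{1/4}$ by Prawitz' theorem, and $\log|H|$ has mean zero on $\T$. Since $\Phi$ is Lipschitz with constant $c_1+\dots+c_m$,
$$
|U(b)-u(b)|\lesssim\int_\T\big|\log|H|\big|\,|d\zeta|=2\int_\T\log^+|H|\,|d\zeta|\le8\int_\T|H|^{\frac14}\,|d\zeta|\lesssim1.
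$$

Finally, put
$$
Q=\sum_{j\ge1}\frac1j\Big|\sum_{k=1}^mc_kz_k^j\Big|^2=\sum_{i,k=1}^mc_ic_k\log\frac1{|1-\ol z_iz_k|}.
$$
The Cauchy--Schwarz inequality yields
$$
E\le\sum_{k=1}^mc_k\big(U(z_k)-U(0)\big)+O(1)\le\sqrt{2EQ}+O(1)\le\frac E2+Q+O(1),
$$
and \eqref{B} follows.

\medskip

The proof of \eqref{A} needs two remarks on composition, which will also serve for the lower estimates. By the distortion theorem and \eqref{bloch}, if the hyperbolic distance between $z$ and $w$ is at most $d$, then
\begin{equation}\label{dist}
|f'(z)|\asymp|f'(w)|,\quad f\in\U,\qquad\text{and}\qquad1+|f(z)|\asymp1+|f(w)|,\quad f\in\SSS,
\end{equation}
with constants depending only on $d$.

Let $\om:\D\to\D$ be univalent. Call a closed arc $J\subsetneq\T$ \emph{regular} for $\om$ if $\om$ extends to a conformal map of a neighborhood of $J$ and $\om(J)\subset\T$. By the reflection principle, a closed arc $I\subsetneq\T$ is the image of a regular arc whenever $\om(\D)$ contains all points of $\D$ close to $I$. If $J$ is regular, then
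$$
\om(r_n\zeta)=\om(\zeta)\left(1-\frac{|\om'(\zeta)|}n+O(n^{-2})\right),\quad\zeta\in J,
$$
so the hyperbolic distance between $\om(r_n\zeta)$ and $r_n\om(\zeta)$ is bounded. Hence
\begin{equation}\label{trans}
|(f\circ\om)'(r_n\zeta)|\asymp|f'(r_n\om(\zeta))|,\quad\zeta\in J,\qquad L_n(f\circ\om,J)\asymp L_n(f,\om(J)),
\end{equation}
for all $f\in\U$, with constants depending only on $\om$ and $J$. This is the first remark.

If $\om(0)=0$ and $f\in\SSS$, then $f^\om=(f\circ\om)/\om'(0)$ belongs to $\SSS$. The second remark is that for each non-empty open set $\mathcal O\subset\SSS$ and each $\xi\in\T$ there exists a conformal map $\om$, with $\om(0)=0$, of $\D$ onto $\D$ minus a Jordan arc which meets $\T$ only at $\xi$, such that
\begin{equation}\label{dense}
\{f^\om:f\in\SSS\}\quad\text{is a compact subset of}\quad\mathcal O.
\end{equation}
Indeed, choose $f_0\in\mathcal O$ which is univalent in a neighborhood of $\ol\D$. For large $M$, remove from $D(0,M)$ a Jordan arc which runs from the circle $|w|=M$ to the curve $f_0(\T)$ and then along this curve, leaving out only a piece of length $1/M$. Let $\sigma_M$ be the Riemann map onto the resulting domain, with $\sigma_M(0)=0$ and $\sigma_M'(0)>0$. By the Carath\'eodory kernel theorem, $\sigma_M\to f_0$ locally uniformly as $M\to\infty$. We have $|f(w)-w|\lesssim|w|^2$ for $|w|\le\frac12$ and $f\in\SSS$. Therefore the choice $\om=\sigma_M/M$ gives $f^\om\to f_0$ locally uniformly in $\D$, and uniformly in $f\in\SSS$. Since $f\mapsto f^\om$ is continuous, \eqref{dense} holds for large $M$. Multiplying $\om$ by a unimodular constant does not change the set in \eqref{dense}, and it moves the end of the slit to $\xi$.

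\medskip

We now show that, for each $\beta>\gamma$,
\begin{equation}\label{unif}
\int_\T\left|\frac{h'(r\zeta)}{h(r\zeta)}\right||d\zeta|\lesssim\frac1{(1-r)^\beta},\quad0\le r<1,\quad h\in\U_0.
\end{equation}
Uniform estimates of this kind are known \cite{CJ,Makarov}, but we include the short argument. Fix $\gamma<\beta'<\beta$, and write $f^*=|f'|/(1+|f|)$. If $h\in\U_0$, then $g=\log h$ is univalent, and \eqref{bloch} gives $|g'(0)|\le4$ and $|g(z)-g(0)|\lesssim\log n$ for $|z|=r_n$.

Take first $h=f-w_f$, where $f\in\SSS$. The sets $g(\D)$ and $g(\D)+2\pi i$ are disjoint, so $v=1/(g-g(0)-2\pi i)$ is bounded and univalent. On $|z|=r_n$ we have $f^*\le|g'|\lesssim|v'|\log^2n$. By the definition of $\gamma$, the closed sets
$$
\left\{f\in\SSS:\int_\T f^*(r_n\zeta)\,|d\zeta|\le jn^{\beta'}\text{ for all }n\ge2\right\},\quad j\in\N,
$$
therefore cover $\SSS$. By Baire's theorem one of them contains a non-empty open set $\mathcal O$. Take $\om$ as in \eqref{dense}, and a regular arc $J$ such that $\om(J)$ is a half circle. By \eqref{dist} and \eqref{trans},
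$$
\int_{\om(J)}f^*(r_n\zeta)\,|d\zeta|\lesssim\int_J(f^\om)^*(r_n\zeta)\,|d\zeta|\lesssim n^{\beta'},\quad f\in\SSS.
$$
Applying this also to $-f(-z)$, we may replace $\om(J)$ by $\T$.

For an arbitrary $h\in\U_0$, the function $F=(g-g(0))/g'(0)$ belongs to $\SSS$, and on $|z|=r_n$ we have
$$
|g'|=\big(|g'(0)|+|g-g(0)|\big)F^*\lesssim F^*\log n.
$$
This gives \eqref{unif} for $r=r_n$, and hence for all $r$, because the integral increases with $r$.

The conformal invariance of $\U_0$ allows us to localize \eqref{unif}. For $h\in\U_0$, define a measure on $\T$ by $d\nu(\zeta)=|g'(r_n\zeta)|\,|d\zeta|$, where again $g=\log h$. Then
\begin{equation}\label{frost}
\nu(I)\lesssim(n|I|)^\beta\quad\text{for all arcs $I$ with }|I|\ge\tfrac1n.
\end{equation}
For $|I|\ge1$ this follows from \eqref{unif}. Otherwise let $\zeta_0$ be the midpoint of $I$, let $b=(1-|I|)\zeta_0$, and let $W$ be the union of the discs $D(r_n\zeta,\frac1{2n})$, $\zeta\in I$. We have $|1-\ol bw|\asymp|I|$ for $w\in W$. Hence $|T_b'(z)|\asymp|I|$ and $1-|z|\asymp(n|I|)^{-1}$ for $z\in T_b^{-1}(W)$. The subharmonicity of $|g'|$, and \eqref{unif} applied to $h\circ T_b$, now give
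$$
\nu(I)\lesssim n\int_W|g'|\,dA\asymp n|I|\int_{T_b^{-1}(W)}|(g\circ T_b)'|\,dA\lesssim n|I|\,(n|I|)^{\beta-1}.
$$

\medskip

We are ready to prove \eqref{A}. Fix $\gamma<\beta<\alpha$, denote the maximum in \eqref{A} by $X$, and consider the subharmonic function
$$
\Psi=\frac{|h'|^2|\Pi|^2}{|h|}=|\Pi|^2\Delta|h|.
$$
Let $0<s\le r_{2n}$ and $Y=X(n(1-s))^{-\alpha}$. In $D(0,s)$ we have $|\Pi|\le2^m$ and $|\Pi|^\tau\le Y/|h|$. Since $h$ is univalent and $\tau<2$,
\begin{equation}\label{area}
\int_{D(0,s)}\Psi\,dA\le\int_\C\min\left\{4^m,\left(\frac Y{|w|}\right)^{\frac2\tau}\right\}\frac{dA(w)}{|w|}\lesssim Y.
\end{equation}

Let $0\le t\le r_n$. We estimate $\Psi(t\zeta)$ by its mean over $D(t\zeta,\frac{1-t}2)$. For a given $z$, the points $\zeta$ for which this disc contains $z$ lie in an arc of length comparable to $1-t$. Thus Fubini's theorem, \eqref{frost} and \eqref{area}, with $s=\frac{1+t}2$, yield
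\begin{equation}\label{slice}
\int_\T\Psi(t\zeta)\,d\nu(\zeta)\lesssim\frac{(n(1-t))^\beta}{(1-t)^2}\int_{D(0,\frac{1+t}2)}\Psi\,dA\lesssim X\frac{(n(1-t))^{\beta-\alpha}}{(1-t)^2}.
\end{equation}

The inequality $|1-w|\le2|1-sw|$, valid for $|w|\le1$ and $0\le s\le1$, shows that $|\Pi(r_n\zeta)|\le2^m|\Pi(t\zeta)|$. Integrating the derivative of $|h|^{1/2}$ along a radius, we therefore obtain
$$
|h(r_n\zeta)|^{\frac12}|\Pi(r_n\zeta)|\lesssim|h(0)|^{\frac12}+\int_0^{r_n}\Psi(t\zeta)^{\frac12}\,dt.
$$
The left-hand side of \eqref{A} is the square of the $L^2(\nu)$-norm of the function on the left here. By Minkowski's inequality, \eqref{frost} and \eqref{slice}, this norm is at most a constant times
$$
\big(|h(0)|n^\beta\big)^{\frac12}+X^{\frac12}\int_0^{r_n}\big(n(1-t)\big)^{\frac{\beta-\alpha}2}\frac{dt}{1-t}\le\left(1+\frac2{\alpha-\beta}\right)X^{\frac12},
$$
where we used $|h(0)|n^\alpha\le X$. This proves \eqref{A} and completes the proof of the upper estimates.

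\medskip

The lower estimates are based on the following assertion. Let $J_1,\dots,J_q$ be pairwise disjoint closed arcs of $\T$. For all large $n$ and each $f\in\SSS$ there exists a univalent $\phi:\D\to\D$ such that $\phi(0)=0$,
\begin{equation}\label{C}
\sup_{z\in\D}|\phi(z)-z|\lesssim\frac1n\quad\text{and}\quad|H_q(n,f^\phi)|\gtrsim n^{-q}\prod_{k=1}^qL_n(f,J_k).
\end{equation}
Here the constants and the least admissible $n$ depend only on $q$ and the arcs.

To prove this, let $A\ge1$, $n\ge\max\{2A,4q\}$ and $\rho=1-\frac An$. The function $\psi(\zeta)=|f'(\rho\zeta)|/f'(\rho\zeta)$ on $\T$ has derivative at most $6n/A$ in modulus, because $(1-|z|^2)|f''(z)/f'(z)|\le6$. By Jackson's theorem there is a Laurent polynomial $R(\zeta)=\sum_{|j|\le n/4}t_j\zeta^j$ with $|R-\psi|\le C/A$ on $\T$, where $C$ is absolute. Fix $A=A(q)$ so that $C/A\le\sin\frac\pi{3q}$. Then
\begin{equation}\label{phase}
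\frac12\le\left|\frac R\psi\right|\le\frac32\quad\text{and}\quad\left|\arg\frac R\psi\right|\le\frac\pi{3q}\quad\text{on }\T.
\end{equation}

The polynomial $V(z)=z^{n+q-1}R(z)$ contains only powers between $\frac34n$ and $\frac32n$. In $\ol\D$ it satisfies $|V|\le\frac32$, and $|V'|\le\frac94n$ by Bernstein's inequality. For $|s|\le1$, put
$$
\phi_s(z)=\rho z+\frac s{10n}V(z).
$$
Then $\phi_s(\D)\subset\D$, $\phi_s(0)=0$, $\phi_s'(0)=\rho$ and $|\phi_s(z)-z|\le(A+1)/n$. Moreover, $\operatorname{Re}\phi_s'>0$, so $\phi_s$ is univalent. As $z\to0$,
$$
f(\phi_s(z))=f(\rho z)+\frac s{10n}f'(\rho z)V(z)+O\big(|z|^{\frac32n}\big),
$$
and $\frac32n>n+2q-2$. Hence, for $0\le j\le2q-2$, the coefficient of $z^{n+j}$ in $f^{\phi_s}$ equals
$$
\rho^{n+j-1}a_{n+j}+\frac s{10n\rho}\int_\T\zeta^{q-1-j}\,d\eta(\zeta),\quad\text{where}\quad
d\eta(\zeta)=\frac{R(\zeta)}{\psi(\zeta)}|f'(\rho\zeta)|\frac{|d\zeta|}{2\pi}.
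$$
Thus $H_q(n,f^{\phi_s})$ is a polynomial in $s$. After reversing the order of the columns, we see that the coefficient of $s^q$ is $\pm(10n\rho)^{-q}$ times
$$
\det\left(\int_\T\zeta^{j-i}\,d\eta(\zeta)\right)_{i,j=0}^{q-1}=\frac1{q!}\int_{\T^q}\prod_{i<j}|\zeta_i-\zeta_j|^2\,d\eta(\zeta_1)\cdots d\eta(\zeta_q),
$$
the equality being Heine's formula. By \eqref{phase}, the product $\prod_kR(\zeta_k)/\psi(\zeta_k)$ has real part at least $2^{-q-1}$ on $\T^q$. We take real parts, restrict the integration to $J_1\times\dots\times J_q$ and use \eqref{dist}. This shows that the coefficient of $s^q$ has modulus $\gtrsim n^{-q}\prod_kL_n(f,J_k)$. By Cauchy's inequality, \eqref{C} holds with $\phi=\phi_s$ for some $s\in\T$.

\medskip

It remains to find functions for which the product in \eqref{C} is large. Put $\theta=2-\sqrt2$, so that $\theta^2=\kappa$, and let
$$
K(z)=\frac z{(1-z)^2},\quad G(z)=\frac z{(1-z)^{\sqrt2}(1+z)^\theta}.
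$$
The function $G$ is starlike, since
$$
\frac{zG'(z)}{G(z)}=\frac{\sqrt2}2\,\frac{1+z}{1-z}+\frac\theta2\,\frac{1-z}{1+z},
$$
and it maps $(-1,1)$ increasingly onto $\mathbb R$. Hence $\om_n=G^{-1}(n^{-\theta}G)$ is a univalent self-map of $\D$, and
$$
F_n=n^\theta K\circ\om_n\in\SSS,\quad F_n'=G'\,\frac{K'\circ\om_n}{G'\circ\om_n}.
$$

Since $|G(-r_n)|\asymp n^\theta$, the points $\om_n(-r_n)$ stay in a compact subset of $\D$. Thus
$$
|F_n'(-r_n)|\asymp|G'(-r_n)|\asymp n^{1+\theta}.
$$
The point $x=\om_n(r_n)\in(0,1)$ satisfies $G(x)\asymp n^{\sqrt2-\theta}$, and so $1-x\asymp n^{-1+\theta/\sqrt2}=n^{-\theta}$. Thus $K'(x)/G'(x)\asymp(1-x)^{-\theta}\asymp n^\kappa$ and $|F_n'(r_n)|\asymp n^{1+\sqrt2+\kappa}$. Altogether,
\begin{equation}\label{two}
|F_n'(r_n)F_n'(-r_n)|\asymp n^{4+\kappa}.
\end{equation}

Let $J_1$ and $J_2$ be disjoint closed arcs centered at $1$ and $-1$. By \eqref{dist}, we have $L_n(f,J_1)\gtrsim|f'(r_n)|/n$ and $L_n(f,J_2)\gtrsim|f'(-r_n)|/n$ for all $f\in\U$. Therefore
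\begin{equation}\label{low2}
L_n(F_n,J_1)L_n(F_n,J_2)\gtrsim n^{2+\kappa}.
\end{equation}
By \eqref{C}, the lower estimate in \eqref{main1} holds for all large $n$. The remaining values of $n$ are covered by $|H_2(n,K)|=1$.

\medskip

Let finally $q\ge3$. Fix a bounded $g\in\SSS$ and a closed half circle $I$. The set $B=\{z:|g(z)|\le\frac18\}$ is a closed Jordan region in $\D$. Join it to a point of $\T\setminus I$ by a radial segment $\ell$ which meets $B$ at one point only, and let $\sigma$ map $\D$ conformally onto $\D\setminus(B\cup\ell)$. Then $I=\sigma(J)$ for an arc $J$ which is regular for $\sigma$.

The function $1/(8g\circ\sigma)$ is a univalent self-map of $\D$. Its range contains all points of $\D$ close to some arc of $\T$, so it has a regular arc. By the growth theorem its modulus is at most $\frac58$ on $rJ$ for all $r$ close to $1$. Since $g$ is bounded, its derivative has modulus $\gtrsim|(g\circ\sigma)'|$. We compose this function with an automorphism of $\D$ from the left and a rotation from the right, and rotate $J$ accordingly. In view of \eqref{trans}, this gives a univalent $\chi_0:\D\to\D$ such that $\chi_0(0)=0$, the point $1$ is interior to a regular arc, $\chi_0(1)=1$, and
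\begin{equation}\label{chi}
\limsup_{r\to1^-}\max_{\zeta\in J}|\chi_0(r\zeta)|<1,\quad L_n(\chi_0,J)\gtrsim L_n(g,I).
\end{equation}
In particular, $1\notin J$.

Let $\chi(z)=\chi_0(z^{2q})^{1/(2q)}$, with the branch for which $\chi(1)=1$. This is an odd univalent self-map of $\D$, and $\pm1$ are fixed points which lie in regular arcs. The preimage of $J$ under $z^{2q}$ consists of $2q$ disjoint closed arcs which do not contain $\pm1$. Let $J_3,\dots,J_q$ be $q-2$ of them, and let $J_1$ and $J_2$ be closed arcs centered at $1$ and $-1$, so short that all $q$ arcs are disjoint. Since $|\chi'(z)|\ge|z|^{2q-1}|\chi_0'(z^{2q})|$, it follows from \eqref{dist} and \eqref{chi} that $L_n(\chi,J_k)\gtrsim L_n(g,I)$ for $k\ge3$.

Put $f_n=F_n^\chi$. For $k\ge3$ and large $n$, the sets $\chi(r_nJ_k)$ stay in a compact subset of $\D$, and there $|F_n'|\asymp1$ because $F_n\in\SSS$. Hence $L_n(f_n,J_k)\gtrsim L_n(g,I)$. Moreover, $|f_n'(\pm r_n)|\asymp|F_n'(\pm r_n)|$ by \eqref{trans}. Together with \eqref{two}, this gives
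\begin{equation}\label{lowq}
\prod_{k=1}^qL_n(f_n,J_k)\gtrsim n^{2+\kappa}L_n(g,I)^{q-2}
\end{equation}
for all large $n$. Therefore \eqref{C} yields
$$
\max_{f\in\SSS}|H_q(n,f)|\gtrsim n^{2+\kappa-q}L_n(g,I)^{q-2}.
$$
By the definition of $\gamma$, we can choose $g$ and $I$ so that $\limsup_n\log L_n(g,I)/\log n$ is as close to $\gamma$ as we please. Since $2+\kappa-q+(q-2)\gamma=\lambda_q$, the proof of Theorem~\ref{T1} is complete.

\section{Proof of Theorem~\ref{T2}}\label{sec3}

Suppose that $f\in\SSS$ satisfies $|H_2(n,f)|\gtrsim n^\kappa$ for all $n$ in an infinite set $\mathcal N$. We run the proof of the upper estimate with $q=2$, $\gamma<\alpha<\kappa$ and $4(\sqrt2-1)<\tau<2$, and denote the resulting points and numbers by $z_k(n)$ and $x_k(n)$, where $x_1(n)\ge x_2(n)$. The three factors in the products of \eqref{up2} are bounded and now have non-zero exponents. For $n\in\mathcal N$ each of them must also be bounded below. This and \eqref{up1} show that
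\begin{equation}\label{extr}
\begin{gathered}
1-|z_k(n)|\asymp\frac1n,\quad|1-\ol{z_1(n)}z_2(n)|\asymp1,\\
x_1(n)+x_2(n)\ge(2+\kappa)\log n-O(1),\quad n\in\mathcal N.
\end{gathered}
\end{equation}
Inequality \eqref{B} for one point gives $x_1(n)\le2\log n+O(1)$. For two points with $c_1=c_2=1$ it gives $x_1(n)+3x_2(n)\le4\log n+O(1)$. Since $\kappa>\frac13$, comparison with \eqref{extr} yields
\begin{equation}\label{levels}
x_2(n)\ge\kappa\log n-O(1),\quad x_1(n)\ge\tfrac32\log n-O(1),\quad n\in\mathcal N.
\end{equation}

After passing to a subset of $\mathcal N$, we may assume that $z_1(n)$ and $z_2(n)$ converge to two distinct points of $\T$. Take a large $m\in\mathcal N$, and then $n\in\mathcal N$ so large that $n>m$ and $x_2(n)\ge x_1(m)$. We apply \eqref{B} to the points $z_1(n)$, $z_2(n)$, $z_1(m)$ with the weights $1$, $\sqrt2-1$, $c$, where $c=\frac1{10}$. Since $|1-\ol{z_1(n)}z_1(m)|\gtrsim\frac1m$ and $|1-\ol{z_2(n)}z_1(m)|\asymp1$, we obtain
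$$
x_1(n)+x_2(n)+\big(2\sqrt2c+c^2\big)x_1(m)\le(2+\kappa)\log n+\big(4c+2c^2\big)\log m+O(1),
$$
where $O(1)$ is independent of $m$ and $n$. By \eqref{extr},
$$
x_1(m)\le\frac{4+2c}{2\sqrt2+c}\log m+O(1)\le1.44\log m+O(1).
$$
This contradicts \eqref{levels} for large $m$, and so $H_2(n,f)=o(n^\kappa)$.

\medskip

For the second assertion, let $\mathcal O\subset\SSS$ be open and non-empty. Let $f_n$ and $J_1,\dots,J_q$ be as in \eqref{lowq}, or, if $q=2$, let $f_n=F_n$ and take the arcs from \eqref{low2}. Choose $\om$ as in \eqref{dense}, with $\xi$ outside these arcs. Then $J_k=\om(J_k')$ for pairwise disjoint regular arcs $J_k'$, and $L_n(f_n^\om,J_k')\asymp L_n(f_n,J_k)$ by \eqref{trans}.

Apply \eqref{C} to $f_n^\om$ and the arcs $J_k'$. The resulting self-maps $\phi$ tend uniformly to the identity as $n\to\infty$, and the functions $f_n^\om$ stay in a compact subset of $\mathcal O$. Hence $(f_n^\om)^\phi\in\mathcal O$ for all large $n$. It follows that the lower estimates of Theorem~\ref{T1} remain valid when $\SSS$ is replaced by $\mathcal O$.

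Now let either $q=2$ and $t_n=\e_nn^\kappa$, or $q\ge2$ and $t_n=n^\lambda$ with a rational $\lambda<\lambda_q$. By what we have just shown, the closed sets
$$
\{f\in\SSS:|H_q(n,f)|\le jt_n\text{ for all }n\in\N\},\quad j\in\N,
$$
have empty interior. There are countably many of them in all, so the complement of their union is residual. Every $f$ in this complement satisfies $\limsup_n|H_q(n,f)|/t_n=\infty$ for all these choices of $q$ and $t_n$. Together with the upper estimate in \eqref{main2}, this proves Theorem~\ref{T2}.

\end{document}
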